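\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\inte}{int}

\begin{document}
\title{Banded random-cluster models on planar graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We condition the random-cluster model on a periodic planar graph to contain a positive density of disjoint parallel clusters. We prove that the resulting surface tension is strictly convex in the interior of its domain, for every $q\ge1$ and all periodic edge weights. This includes Bernoulli percolation and the models underlying the Ising and Potts models, at every temperature.

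As a consequence, when a domain of size $n$ has order $n$ prescribed boundary connections, the clusters making these connections converge to the leaves of a unique measured foliation.
\end{abstract}

\tableofcontents

\section{Introduction}

A limit shape theorem has two halves. The first is a variational principle, which holds for a wide class of lattice models. The second is strict convexity of the surface tension, without which the minimizer need not be unique. For dimers, strict convexity follows from an exact formula \cite{CKP,KOS}.

Kenyon \cite{Kenyon} extended this theory to spanning forests with a positive density of parallel bi-infinite trees. His limit shapes are measured foliations. He observed that the Fortuin--Kasteleyn random-cluster models have states of the same kind, which he called \emph{banded}, and that the variational method should apply to them too. For forests, however, strict convexity comes from the spectral curve of a determinant, and no such determinant is available for the random-cluster model. We prove strict convexity for these models here.
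\medskip

Let $\G$ be a $3$-connected $\Z^2$-periodic planar graph. Fix periodic edge parameters $p_e\in(0,1)$ and a cluster weight $q\ge1$. Given a \emph{slope} $u\in\R^2$, ask that a box of side $n$ be crossed by distinct open clusters, one near each of the lines $u\cdot v\in2\Z$. This is possible when $u$ lies in a certain convex polygon $N$, and it has probability about $e^{-n^2(\sigma(u)-\sigma(0))}$. The convex function $\sigma$ is the \emph{surface tension}; it is defined in (\ref{sigmadef}) below.

\begin{theorem}\label{main}
Every supporting plane of $\sigma:N\to\R$ touches its graph at exactly one point. In particular $\sigma$ is strictly convex in the interior of $N$, its Legendre dual is $C^1$, and every interior slope carries an ergodic measure of maximal free energy.
\end{theorem}

The Legendre dual is the analog of the Ronkin function of \cite{KOS,Kenyon}.

Now take a domain of size $n$ and a noncrossing pairing of some of its boundary vertices. Condition the random-cluster measure so that each pair is connected and different pairs lie in different clusters. The pairing is encoded by its dual tree. Suppose that these trees, rescaled by $1/n$, converge to a finite metric tree $\T$, and that the pairing does not force maximal density. The precise hypotheses are in Section \ref{limitsection}.

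\begin{theorem}\label{limitshape}
There is a unique map $f_0$ from the limiting domain to $\T$ which has the given boundary values and minimizes $\int\sigma(\nabla f)$. For every $\delta>0$, outside an event of probability $e^{-cn^2}$, each connecting cluster lies within distance $\delta n$ of the corresponding level set of $f_0$.
\end{theorem}

The level sets of $f_0$, with the transverse measure $|df_0|$, form a measured foliation. Its singularities lie over the branch points of $\T$. Their positions are not prescribed; the minimization selects them.
\medskip

The closest earlier results concern random height functions. Sheffield \cite{Sheffield} proved strict convexity for convex nearest-neighbor potentials, by cluster swapping. Lammers and Tassy \cite{LT} treated Lipschitz height functions with a stochastically monotone specification, under a condition on the extreme slopes. The correspondence of Baxter, Kelland and Wu \cite{BKW} attaches a height function to the random-cluster model. Its weights are positive when $q\ge4$, and in special cases such as the self-dual square lattice, and those cases are within reach of the methods of \cite{Sheffield,LT}. For $1\le q<4$ the weights are in general complex. As far as we know, Theorem \ref{main} is new even for bond percolation on $\Z^2$ with $p\ne\frac12$.

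Aizenman \cite{Aizenman} showed that $k$ spanning clusters in critical planar percolation have probability $e^{-\Theta(k^2)}$. D'Alimonte \cite{DA} found the scaling limit of a fixed number of disjoint subcritical clusters. Menz and Tassy \cite{MT} proved a variational principle for tree-valued height functions. Our Sections \ref{background} and \ref{limitsection} adapt arguments from \cite{CKP,Sheffield,MT,Kenyon}.
\medskip

The main part of the proof of Theorem \ref{main} has three steps.

First, a family of disjoint crossing clusters is positively associated and monotone in its boundary data. Here we build on the Markov chain of van den Berg, H\"aggstr\"om and Kahn \cite{BHK}. Resampling one curve at a time is also familiar from \cite{CH,BPW}. Monotonicity makes the spacing between clusters log-concave in an integrated sense, so the spacing cannot concentrate on two separate values.

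Second, if we keep one cluster in every $m/2$ and sum over the others, the remaining clusters repel \emph{strictly}. We can therefore add a weak attraction between them without losing monotonicity.

Third, if two phases coexisted, a suitable attraction, however weak, would make the spacing concentrate on the values of these two phases. This contradicts the first step. Slope zero and the boundary of $N$ need separate arguments.

\section{Background}\label{background}

We use the following standard properties of the random-cluster model with $q\ge1$: finite energy, the FKG inequality, the domain Markov property and comparison of boundary conditions. See \cite{Grimmett}. The letters $c,C$ denote positive constants that may change from line to line.

\subsection{Clusters and heights}

Let $Q$ be the bipartite incidence graph between the vertices of $\G$ (\emph{primal} vertices) and its faces (\emph{dual} vertices). Let $d$ be the graph distance in $Q$. Neighbors and connected sets refer to $Q$.

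Each face of $Q$ is a quadrilateral, called a \emph{tile}. Its diagonals are an edge of $\G$ and the dual edge. A \emph{configuration} $\omega$ selects one diagonal in each tile. The tile is \emph{open} if this diagonal is primal, and \emph{closed} otherwise. The \emph{clusters}, primal and dual, are the components formed by the selected diagonals, including isolated vertices. An object has \emph{color} $j$ if it is primal and $j$ is even, or dual and $j$ is odd. A tile has the color of its selected diagonal.

A configuration on a finite set of tiles has weight
$$W(\omega)=q^{\beta(\omega)}\prod_{e\text{ open}}\frac{p_e}{q(1-p_e)},$$
where $\beta$ is the number of independent open cycles. In a disk, $\beta$ is also the number of dual clusters that do not reach the boundary. Normalizing $W$ gives the free random-cluster measure $\phi$. Changing $k$ tiles, or cutting the domain along $k$ edges of $Q$, changes $\log W$ by $O(k)$.

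A \emph{height function} is a color-preserving graph homomorphism from $Q$ to a properly two-colored tree. The tree is $\Z$ unless we say otherwise. A height function is a \emph{witness} for $\omega$ if it is constant on clusters. Every height function is a witness for some configuration, since on each tile it is constant on a diagonal. A configuration has many witnesses. We always count configurations, and never witnesses.

A random element of a finite partially ordered set is \emph{associated} if its increasing functions are positively correlated. Suppose that $X$ is associated, and that the law of $Y$ given $X$ is associated and stochastically increasing in $X$. Then $(X,Y)$ is associated, by the conditional covariance formula. Hence the limit law of a Markov chain built from such steps is associated.

\subsection{The polygon of slopes}

There is a norm on $\R^2$ such that $d(v,w)=\|v-w\|+O(1)$, and its unit ball is a polygon with rational vertices \cite{Burago,KS}. Let $\|\cdot\|_*$ be the dual norm and $N$ its unit ball.

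For primitive $z\in\Z^2$, consider the cylinder $Q/\Z z$. A closed walk there decomposes into simple cycles and backtracks, and by planarity a simple cycle has class $0$ or $\pm z$. So a shortest cycle of class $z$ has length $\|z\|$, and its lift is a geodesic of $Q$. We call these lifts \emph{$z$-geodesics}.

\begin{lemma}[Patching]\label{patch}
Let $f$ map the plane to a tree, with Lipschitz constant $1-\eta<1$ for $\|\cdot\|$. Let $h_k$ be color-preserving maps on vertex sets $R_k$, each $1$-Lipschitz for $d$ and within $\delta_k$ of $f$. If $R_k$ and $R_l$ are at distance at least $(\delta_k+\delta_l+C)/\eta$ for $k\ne l$, then the $h_k$ extend to a single height function.
\end{lemma}

\begin{proof}
The union $h$ of the $h_k$ is $1$-Lipschitz. Extend it one vertex $v$ at a time. The balls of radius $d(v,w)$ about the points $h(w)$ meet pairwise, so in a tree they have a common vertex. If this vertex has the wrong color, it is strictly inside every ball, and we use one of its neighbors.
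\end{proof}

For integer heights one can use the extension $\min_w(h(w)+d(w,\cdot))$, which preserves periodicity.

\subsection{Surface tension and phases}

Let $\Lambda_L$ be a box of $L\times L$ fundamental domains. Let $Z_L(u,\eps)$ be the total weight of the configurations on $\Lambda_L$ having a witness with $|h(v)-u\cdot v|\le\eps L$ on $\Lambda_L$. For $u\in N$ put
\be\label{sigmadef}
\sigma(u)=-\lim_{\eps\to0}\limsup_{L\to\infty}L^{-2}\log Z_L(u,\eps).
\ee
Every configuration has a witness with values in $\{0,1\}$, so $-\sigma(0)$ is the usual free energy.

\begin{lemma}\label{convex}
The function $\sigma$ is even, convex and continuous on $N$. For $u\in\inte N$ the $\limsup$ in (\ref{sigmadef}) can be replaced by $\liminf$.
\end{lemma}

\begin{proof}
By its definition, $\sigma$ is even, bounded and lower semicontinuous. Fill a large region with boxes of a fixed large side $L$, and remove collars of width $O(\eps L)$. Patching along $f(v)=u\cdot v$ proves the last assertion. Patching along a function whose gradient alternates between $u_1$ and $u_2$ on parallel bands proves convexity in $\inte N$.

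The composition of a witness with a color-preserving homomorphism $\Z\to\Z$ is again a witness. Hence $\sigma(su)\le\sigma(u)$ for $0\le s\le1$, and so $\sigma(u)=\lim_{s\uparrow1}\sigma(su)$. This gives convexity on $N$. A bounded lower semicontinuous convex function on a polygon is continuous.
\end{proof}

Let $\nu$ be a $\Z^2$-invariant law of a configuration together with the gradient of a witness. Its \emph{slope} is defined by $u\cdot v=\E(h(v)-h(0))$ for $v\in\Z^2$. If $\nu$ is ergodic, then $h(v)-h(0)=u\cdot v+o(L)$ uniformly on $\Lambda_L$, in probability. Writing $\mathrm{Ent}$ for entropy, define the \emph{free energy}
$$\Phi(\nu)=\lim_{L\to\infty}L^{-2}\big(\mathrm{Ent}(\omega|_{\Lambda_L})+\E\log W(\omega|_{\Lambda_L})\big).$$
The quantity $\mathrm{Ent}+\E\log W$ is subadditive up to boundary terms. As usual, $\Phi$ is therefore upper semicontinuous, and it is the average of its values on ergodic components. Moreover, suppose the spatial averages of measures on growing parallelograms converge to $\nu$. Then
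\be\label{usc}
\limsup\frac{\mathrm{Ent}+\E\log W}{\text{area}}\le\Phi(\nu).
\ee
It follows that
\be\label{variational}
\max\{\Phi(\nu):\nu\text{ has slope }u\}=-\sigma(u).
\ee
Indeed, $\Phi\le-\sigma$ holds for ergodic measures by the ergodic theorem, and in general by convexity. Equality is attained by applying (\ref{usc}) to the measures counted by $Z_L(u,\eps)$.

A \emph{face} is a nonempty set $\F=\{\sigma=\alpha\}$, where $\alpha\le\sigma$ is affine. A \emph{phase} is an ergodic maximizer in (\ref{variational}). Let $\M(\F)$ be the compact set of all maximizers with slope in $\F$. The ergodic components of a measure in $\M(\F)$ are almost surely phases with slopes in $\F$. In particular, every extreme point of $\F$ is the slope of a phase. To prove Theorem \ref{main} we must show that every face is a point.

\section{Strip graphs and monotonicity}

\subsection{Banded configurations}

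Fix a basis $z,z'$ of $\Z^2$ and a $z$-geodesic $\ell$, and put the origin at a vertex of $\ell$. We call $z$ the upward direction. For large $n$ let $\Sigma$ be the strip with \emph{sides} $\ell$ and $\ell+nz'$. Since the sides are geodesics, distances in $\Sigma$ and in $Q$ agree. The translates $\ell+jz'$ contained in $\Sigma$ are called \emph{lines}.

Give the dual vertices on the sides odd \emph{labels} $\xi$, increasing upward in steps of $0$ or $2$. The \emph{terminals} $x_i,y_i$ are the primal vertices, one on each side, between the labels $2i-1$ and $2i+1$. If $u\in\inte N$ and $u\cdot z>0$, rounding a linear function of arclength gives \emph{labels of slope $u$}, with $\xi(v)=u\cdot v+O(1)$.

A configuration is \emph{banded} if $x_i$ and $y_i$ lie in one cluster $C_i$ for each $i$, and the $C_i$ are distinct. Let $L_i$ be the set of vertices below $C_i$. Precisely, these are the vertices joined to a dual side vertex of label less than $2i$ by a path of $Q$-edges and selected dual diagonals avoiding $C_i$. Define the set $U_i$ above $C_i$ in the same way, and put
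$$V_{2i}=\Sigma\setminus L_i,\qquad V_{2i+1}=U_i.$$
The boundary of $V_j$ is a primal--dual interface crossing the strip. This gives the following facts.
\begin{enumerate}[(i)]
\item Each $V_j$ is a union of clusters, and $V_{j+1}\subset V_j$.
\item An edge of $Q$ leaving $V_j$ goes from color $j$ to color $j-1$, and the clusters of both its ends reach the sides. In particular the neighbors of $V_{j+1}$ lie in $V_j$.
\item On the tiles meeting $L_i$, the primal vertices outside $L_i$ include $x_i$ and $y_i$, and they are all connected by open diagonals of these tiles. The same holds for $U_i$.
\end{enumerate}
One configuration is \emph{higher} than another if its sets $V_j$ are smaller.

A configuration is banded exactly when it has a witness extending $\xi$. In one direction, take $g(v)=\max\{j:v\in V_j\}$, and let $h(v)$ be whichever of $g(v),g(v)+1$ has the color of $v$. We always use this witness for a banded configuration. Conversely, given a witness, consider the tiles whose dual vertices have heights $2i-1$ and $2i+1$. They are open, and their diagonals have odd degree only at $x_i$ and $y_i$. So they contain a path from $x_i$ to $y_i$ at height $2i$.

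\subsection{Two clusters}

The next lemma is a variant of the conditional association theorem of \cite{BHK}, and we use their Markov chain.

\begin{lemma}\label{two}
Take a random-cluster measure with $q\ge1$ on a finite graph. Condition two vertex-disjoint subgraphs $S,S'$ to be open and not connected to each other. Let $K,K'$ be the unions of the open clusters meeting them. Given vertex sets $B$ and numbers $\theta_B\in(0,1]$, multiply the weights by $\prod_{B\cap K\ne\emptyset}\theta_B$.

Order pairs of subgraphs by inclusion in the first entry and reverse inclusion in the second. Then $(K,K')$ is associated, and it is stochastically increasing in $(S,S')$.
\end{lemma}

\begin{proof}
Mark each $B$ disjoint from $K$ independently with probability $1-\theta_B$. Let $K^*$ be the union of the clusters meeting $S'$ or a marked set.

Given $K$, the rest of the configuration is a random-cluster configuration on the remaining vertices with $S'$ open, independent of the marks. So $K^*$ is conditionally associated, decreasing in $K$ and increasing in $S'$. Given $K^*$ and the marks, the factors $\theta_B$ are constant, and the rest is a random-cluster configuration with $S$ open. So $K$ is conditionally associated, decreasing in $K^*$ and increasing in $S$.

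The chain $K\to K^*\to K$ is therefore monotone and preserves association. It converges, since from every state it moves to $K=S$ with positive probability. This proves the lemma for $K$. Finally, given $K$, the set $K'$ is associated, decreasing in $K$ and increasing in $S'$.
\end{proof}

\subsection{Many clusters}

A \emph{floor} is a set $A$ of primal vertices of $\Sigma$ containing all sufficiently low ones and no sufficiently high ones. We require $A$ to be connected when vertices with a common neighbor are declared adjacent. A \emph{ceiling} $A'$ is defined symmetrically.

Fix an even number $m=2s+2\ge4$ and $s$ consecutive pairs of terminals, numbered $1,\dots,s$. Consider the configurations in which all tiles meeting $A\cup A'$ are closed and the $s$ pairs are joined by distinct clusters. Let $F(A,A')$ be their total weight and, when it is positive, $P_{A,A'}$ their law. Define $V_2,\dots,V_{m-1}$ as before, and put $V_1=\Sigma\setminus A$ and $V_m=A'$. The neighbors of $V_{j+1}$ still lie in $V_j$, so
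\be\label{apart}
F(A,A')>0\quad\Longrightarrow\quad d(A,A')\ge m.
\ee
A \emph{penalty} on a cluster is a factor $\prod\theta_B$, with $\theta_B\in(0,1]$, taken over those sets $B$ in a given family of connected sets which the cluster meets.

\begin{lemma}\label{many}
Under $P_{A,A'}$ the family $(V_j)$ is associated. It becomes stochastically higher if we enlarge $A$, shrink $A'$ or raise the terminals. Both statements remain true with a fixed penalty on one cluster $C_k$, where $1<k<s$.
\end{lemma}

\begin{proof}
For $2\le j\le m-1$ we define the \emph{$j$-update}. Keep the tiles meeting $V_{j+1}$ or $\Sigma\setminus V_{j-1}$; no tile meets both. Resample the other tiles, which we call \emph{free}. By (iii), every choice of the free tiles is allowed, and among the sets $V_{j'}$ only $V_j$ can change.

To describe the update, \emph{freeze} the kept tiles: give color $j$ to those meeting $V_{j+1}$ and color $j-1$ to the others. By (i) and (ii), each diagonal erased in this way belongs to a cluster all of whose incident tiles are kept. By the two descriptions of $\beta$, freezing multiplies the weight by a factor independent of the free tiles. (Truncate the strip far away to make this factor finite.) So the free tiles have the random-cluster law with the frozen boundary condition.

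Suppose $j=2i+1$. In the frozen configuration let $K$ be the open cluster containing the bottom of the strip. By (iii), $K\setminus L_i=C_i$, and $V_j$ is the set above $K$. The case of even $j$ is symmetric. In both cases $V_j$ is an increasing function of the set of tiles of color $j$ in the frozen configuration, and it shrinks when the terminals are raised. By FKG and comparison of boundary conditions, the update is monotone and preserves association.

Perform the updates $j=2,\dots,m-1$ in turn. With positive probability all free tiles receive color $j$ each time. The result is the lowest state. It depends only on $A$ and the terminals, and monotonically on these. So the chain converges, and two chains with ordered data can be started in order. This proves the lemma without penalty.

With a penalty, replace the four updates $j=2k-1,\dots,2k+2$ by two block updates. For $i=k-1$ and $i=k$, keep the tiles meeting $L_i$ or $U_{i+1}$ and resample the rest. As before we may freeze the kept tiles, this time to be open. They form subgraphs $S$ and $S'$, and the only constraint is that these are not connected.

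Take $i=k$. A connected set $B\not\subset L_k$ meets $C_k$ if and only if it meets the frozen cluster $K$. For $B\subset L_k$, neither event depends on the free tiles. So Lemma \ref{two} shows that this update is monotone and preserves association. The case $i=k-1$ is symmetric. The remaining updates do not change $C_k$, and the lowest state is reached as before.
\end{proof}

\subsection{Strict repulsion}

Call a function $f\ge0$ of a floor and a ceiling \emph{repulsive} if
\be\label{rep}
f(A_1,A_1')\,f(A,A')\le f(A_1,A')\,f(A,A_1')\qquad\text{for }A\subset A_1,\ A'\subset A_1'.
\ee
Given a finite set $B$, fix any family of its $\Z^2$-translates lying in $\Sigma$ at distance at least $10m$ from the sides. Let $M_B(A,A')$ count the members of the family that meet both $A$ and $A'$. The function $e^{-\lambda M_B}$ is repulsive for every $\lambda\ge0$. We now show that $F$ is repulsive enough to absorb a factor with the opposite sign.

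\begin{prop}\label{strict}
Let $B$ be the $m/2$-neighborhood of a finite connected set $J$. There is $\lambda_0(m,B)>0$, independent of $n$ and of the terminals, such that $Fe^{\lambda M_B}$ is repulsive for $0\le\lambda\le\lambda_0$.
\end{prop}

\begin{proof}
We may assume that the left side of (\ref{rep}) is positive. Floors and ceilings can be grown one vertex at a time, so by telescoping we may take $A_1=A\cup\{x\}$ and $A_1'=A'\cup\{y\}$. Put
$$\pi^+=\frac{F(A_1,A')}{F(A,A')},\qquad \pi^-=\frac{F(A_1,A_1')}{F(A,A_1')}.$$
These are the probabilities that $x$ is isolated under $P_{A,A'}$ and $P_{A,A_1'}$. Couple these two measures in order, and call the samples the \emph{upper} and \emph{lower} copies. Any sequence of coupled updates preserves their laws and their order.

The vertex $x$ shares a neighbor with $A$, so it lies in $L_1\cup C_1$. After a $2$-update it is isolated exactly when it is isolated in the frozen configuration. If this happens in the lower copy, it happens in the upper copy. Thus $\pi^-\le\pi^+$, which is the case $\lambda=0$.

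The factor $e^{\lambda M_B}$ changes the ratio of the two sides of (\ref{rep}) by at most $e^{\lambda|B|}$. It has no effect unless some translate of $B$ contains $x$ and $y$ and misses $A\cup A'$. Suppose that $B$ itself does so. It suffices to prove
\be\label{gain}
\pi^+-\pi^-\ge c(m,B)>0.
\ee

Put $\kappa=m/2+1$. Let $\Gamma$ be the set of vertices of color $\kappa$ within distance $1$ of $J$. It is connected by diagonals of tiles. Using parity,
\be\label{Gamma}
d(\Gamma,A\cup A')\ge\kappa,\qquad d(x,\Gamma),\,d(y,\Gamma)\le\kappa-2=m-\kappa.
\ee
Write $\Gamma^1$ for the $1$-neighborhood of $\Gamma$. By (\ref{apart}), $d(A_1,A_1')\ge m$.

We run the updates $j=2,\dots,\kappa-1$ and then $j=m-1,\dots,2$. Each time we prescribe, in both copies, the free tiles within distance $5m$ of $B$:
\begin{itemize}
\item in the upward pass they all have color $j$;
\item in the downward pass they all have color $j-1$, except that for $j=\kappa$ the tiles with two vertices in $\Gamma$ have color $\kappa$.
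\end{itemize}
Use the sequential monotone coupling, and reveal these tiles first. By finite energy, all the prescriptions hold with probability at least $c(m,B)$. We show that $x$ is then isolated in the upper copy only. Below, $\Pi$ denotes a connected set near $B$. Each induction step enlarges $\Pi$ by distance one, so we never leave the prescribed region.

\emph{The lower copy.} After step $j$ of the upward pass, (ii) and the prescription show that the outer end of an edge leaving $V_j$ near $B$ is adjacent to $\Sigma\setminus V_{j-1}$; otherwise it would be isolated. By induction on $j$,
$$y\in\Pi,\quad d(\Pi,A)\ge j\quad\Longrightarrow\quad\Pi\subset V_j.$$
Indeed, the induction hypothesis puts the $1$-neighborhood of $\Pi$ in $V_{j-1}$, so $\Pi$ contains no edge leaving $V_j$. Apply this to the union of $\Gamma^1$ and a geodesic from $\Gamma$ to $y$. We get $\Gamma^1\subset V_{\kappa-1}$.

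At step $\kappa$ of the downward pass, each tile with two vertices in $\Gamma$ is therefore either free, and of color $\kappa$, or meets $V_{\kappa+1}$. In both cases its two vertices in $\Gamma$ lie on the same side of the boundary of $V_\kappa$. But $V_\kappa$ contains the ball of radius $m-\kappa$ about $y$, which meets $\Gamma$. Hence $\Gamma\subset V_\kappa$. By (\ref{Gamma}), $x\in V_2$ at the end. So $x\in C_1$, and $x$ is not isolated.

\emph{The upper copy.} We claim that after step $j$ of the downward pass,
\be\label{exclude}
\Pi\cap A\ne\emptyset,\quad d(\Pi,A')>m-j\quad\Longrightarrow\quad\Pi\cap V_j=\emptyset.
\ee
This is trivial for $j=m$. The induction step is as above, once we know that the inner end of an edge leaving $V_j$ near $B$ is adjacent to $V_{j+1}$. For $j\ne\kappa$ this follows from (ii) and the prescription.

For $j=\kappa$, let $\Pi_0$ be a path of length two from $A$ to $x$. Apply (\ref{exclude}) at level $\kappa+1$ to the union of $\Pi_0$, $\Gamma^1$ and a geodesic from $x$ to $\Gamma$. It gives $\Gamma^1\cap V_{\kappa+1}=\emptyset$. So after step $\kappa$ the cluster of any vertex of $\Gamma\cap V_\kappa$ is contained in $\Gamma$, and does not reach the sides. By (ii), no edge leaves $V_\kappa$ from $\Gamma$, and the induction continues.

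Finally (\ref{exclude}) with $\Pi=\Pi_0$ gives $x\notin V_2$. Then no tile at $x$ meets $V_3$, and the last update leaves all of them closed. So $x$ is isolated, which proves (\ref{gain}).
\end{proof}

\subsection{A perturbed measure}\label{perturbed}

Take labels of slope $u\in\inte N$, and suppose that $T=m/(u\cdot z)$ is a positive integer. Then $\xi(v+Tz)=\xi(v)+m$. Call the clusters $D_i=C_{im/2}$ \emph{special}; the height of $D_i$ is $im$.

Let $B_*$ be a set as in Proposition \ref{strict}, and let $B_1,B_2$ be finite connected sets. Let $n_*(v),n_1(v),n_2(v)$ be the numbers of special clusters meeting their translates by $v\in\Z^2$. We consider banded configurations of period $n!\,z$, and put
\be\label{Psi}
\Psi=\sum_v\Big[-2n_*(v)+(n_*(v)-1)_+-(n_1(v)-1)_+-(n_2(v)-1)_+\Big].
\ee
The sum is over one period of those $v$ for which all three translates lie in $\Sigma$ at distance at least $10m$ from the sides. Let $P_{\lambda,n}$ be the probability measure proportional to $We^{\lambda\Psi}$, where $W$ is the weight per period. It is invariant under translation by $Tz$.

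Fix a line $\ell+v$, and divide it into the segments from $v+tz$ to $v+(t+1)z$, for $t\in\Z$, each including only its first endpoint. Let $Y_i$ and $Y_i'$ be the indices of the first and last segments meeting $D_i$. The \emph{spacing} $S=Y_1-Y_0$ satisfies $\E S=T$ and $S\ge m/\|z\|-1$.

\begin{prop}\label{logconcave}
For $0\le\lambda\le\lambda_0(m,B_*)$ and every line, the sequence
$$G(t)=\E\,(Y_1-Y_0'-t)_+,\qquad t\in\Z,$$
is log-concave.
\end{prop}

\begin{proof}
Let $X_i$ be the pair of sets below and above $D_i$. We first show that $(X_i)$ is associated, and that it becomes stochastically higher when the terminals are translated upward by a multiple of $z$. We allow further fixed penalties on the special clusters.

\emph{Updating one special cluster.} Resample $X_i$ given the others. Let $A$ be the floor of primal vertices not above $D_{i-1}$, and $A'$ the ceiling of primal vertices not below $D_{i+1}$.

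A connected set meets special clusters with consecutive indices. So the terms $(n_\bullet-1)_+$ in (\ref{Psi}) count consecutive pairs of special clusters meeting the set. Given $D_{i\pm1}$, the coefficient in $\Psi$ of the event that $D_i$ meets $B_*+v$ is thus $-2$, $-1$ or $0$. The coefficients for $B_1$ and $B_2$ are also nonpositive. Hence $e^{\lambda\Psi}$ acts as a penalty on $D_i$, determined by $A$ and $A'$. By Lemma \ref{many}, with $2m$ in place of $m$, the conditional law of $X_i$ is associated and monotone in the terminals.

This law gives to a value $X$ the weight
$$\widetilde F(A,A'_X)\,w(X)\,\widetilde F(A_X,A'),\qquad \widetilde F=Fe^{\lambda(M_{B_*}-M_{B_1}-M_{B_2})}.$$
Here $A_X,A_X'$ are the floor and ceiling defined by $X$, and $w$ does not depend on $A$ or $A'$. By Proposition \ref{strict}, $\widetilde F$ is repulsive. So enlarging $A$ reweights the law by an increasing function of $X$, and enlarging $A'$ reweights it by a decreasing function. By association, these changes raise and lower the law respectively. To compare two ordered sets of data, first raise the ceiling, then the terminals, then the floor; the total weight stays positive throughout. Thus the update is monotone and preserves association.

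\emph{Convergence.} Sweep repeatedly around the period, each time placing $X_i$ in its lowest position given $X_{i-1}$. Any finite number of such steps has positive probability. Let $A$ be the floor of the initial $X_0$. Unrolled on the strip, the sweeps produce a sequence $X_1,X_2,\dots$. By induction, this sequence is lower than that of any banded configuration whose terminals are the same or higher and whose clusters $C_1,C_2,\dots$ avoid $A$.

Let $\widetilde\omega$ be any periodic state with the same or higher terminals, and let $\widetilde h$ be its witness. Its labels are at most $\xi\le d(\cdot,A)$. So $\min(\widetilde h,d(\cdot,A))$ has the same labels as $\widetilde h$. It equals $\widetilde h$ high up, because $u\cdot z<\|z\|$. It is therefore a witness for a configuration of the kind just described, which agrees with $\widetilde\omega$ high up. After enough sweeps, then, our state is lower than $\widetilde\omega$. So there is a lowest state, it is accessible from every state, and it is monotone in the terminals. This proves the claims about $(X_i)$.

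\emph{Log-concavity.} The event $E_a=\{Y_0'<a\}$ says that an upward ray lies above $D_0$, and it is decreasing. The event $E^b=\{Y_1\ge b\}$ says that a downward ray lies below $D_1$, and it is increasing. Let $f(a,b,k)$ be the probability of $E_a\cap E^b$ when the terminals are translated by $kz$. Let $P^{a,b,k}$ be the corresponding conditional law. It is a limit of laws with penalties on the two rays. So it is associated, and stochastically increasing in $(a,b,k)$ wherever it is defined.

For $k\le k'$ we claim that
$$f(a,b,k)\,f(a',b',k')\le f(a\wedge a',b\wedge b',k)\,f(a\vee a',b\vee b',k').$$
Assume that the left side is positive, and put $P=P^{a,b\wedge b',k}$ and $P'=P^{a\vee a',b',k'}$. After division by $f(a,b\wedge b',k)f(a\vee a',b',k')$, the claim reads
$$P(E^b)P'(E_{a'})\le P(E_{a'})P'(E^b).$$
This holds because $P'$ is higher than $P$.

The four functions theorem \cite{AD} implies that such log-supermodularity is preserved by summing over one variable. By translation, $\sum_kf(a,b,k)=G(b-a)$. Taking $(a,b)=(1,t)$ and $(a',b')=(0,t+1)$ gives $G(t-1)G(t+1)\le G(t)^2$.
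\end{proof}

\section{\texorpdfstring{$\Z^2$}{Z2}-periodic graphs}

We now prove Theorem \ref{main}. A face with more than one point either contains the origin, or avoids the origin and meets $\inte N$, or lies in a side of $N$. These cases are excluded by Propositions \ref{origin}, \ref{interior} and \ref{side}.

\subsection{Faces containing the origin}

\begin{prop}\label{origin}
If $u\in\inte N\setminus\{0\}$, then $\sigma$ is not affine on the segment $[0,u]$.
\end{prop}

\begin{proof}
We show that spreading the clusters apart gains weight. Choose $z$ with $u\cdot z>0$ and labels of slope $u$. Let $\phi$ be the free measure on $\Sigma$, and use only the terminals $i=1,\dots,2n+1$. They span a parallelogram of area $a\sim4n^2/(u\cdot z)$.

Fix a small $\eps>0$, and let $R_i$ be the $\eps n$-neighborhood in $\Sigma$ of the segment $[x_i,y_i]$. Let $E_i$ be the event that $x_i$ and $y_i$ are connected. For odd $i$, require in addition that their cluster lies in $R_i$. Let $E$ be the event that all the $E_i$ occur, with distinct clusters. Patching gives
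\be\label{o1}
\log\phi(E)\ge-a(\sigma(u)-\sigma(0))-o(n^2).
\ee

Apply Proposition \ref{strict} with $m=4$, taking for $J$ a piece of $\ell$ of $t\ge4/(u\cdot z)+3$ periods. Put $\lambda=\lambda_0(4,B)$, which does not depend on $\eps$. Let $i$ be even. Condition on the clusters up to $C_{i-1}$, which defines a floor $A$. Let $C$ be a possible value of $C_{i+1}$, with ceiling $A'$. Approximate $\phi$ by the free measure between a very low floor $A_0$ and a very high ceiling $A_0'$. Write $Z$ for the analog of $F$ with no connection required. Then
$$\frac{F(A,A')}{Z(A,A_0')}\le e^{-\lambda M_B(A,A')}\,\frac{F(A,A_0')}{Z(A,A_0')}\,\frac{F(A_0,A')}{F(A_0,A_0')}\le e^{-\lambda M_B(A,A')}\,\frac{F(A_0,A')}{Z(A_0,A_0')}.$$
The first inequality is Proposition \ref{strict}. The second holds because connection probabilities increase with the domain. Multiply by the weight of $C$ and of everything above or inside it, and use monotonicity in the domain once more. We find that the conditional probability of $E_i\cap\{C_{i+1}=C\}$, with distinct clusters, is at most
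$$e^{-\lambda M_B(A,A')}\,\phi(E_i)\,\phi(C_{i+1}=C).$$

Consider the translates of $B$ along one line. Each of the $n+1$ odd clusters meets at least $t$ of them. At most $4n/(u\cdot z)+O(\eps n)$ of them meet any odd cluster. Summing over lines, we see that on $E$ the numbers $M_B$ add up to at least $n^2$. Hence
\be\label{o2}
\log\phi(E)\le-\lambda n^2+\sum_i\log\phi(E_i).
\ee

Now translate the $i$th terminals and $R_i$ by $ikz$, where $k=\lceil C\eps n\rceil$ is large enough to separate the sets $R_i$. Let $E'$ be the event corresponding to $E$. Given some of the odd clusters, the probability that the next one takes a specified value can only increase, by comparison of boundary conditions. Given all of them, the even connections have probability at least $\prod\phi_{R_i}(E_i)$, where $\phi_{R_i}$ is the free measure on $R_i$.

Moreover $\phi_{R_i}(E_i)\ge e^{-o(n)}\phi(E_i)$ for even $i$. Indeed, $\phi(E_i)$ is at most the connection probability for the free measure on the plane. The exponential rate of the latter is approached inside $R_i$ by using FKG to concatenate connections in boxes of fixed large size. Thus
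\be\label{o3}
\log\phi(E')\ge\sum_i\log\phi(E_i)-o(n^2).
\ee

Put $s=(1+k\,u\cdot z/2)^{-1}$. The new terminals span a parallelogram of area $a/s+O(\eps n^2)$ and perimeter $O(\eps n^2)$. On $E'$ there is a witness within $O(1)$ of $su\cdot v$ throughout this parallelogram. So copies of it can be patched with gaps of bounded width. This bounds the weight of $E'$ in terms of $\sigma(su)$, and gives
\be\label{o4}
\log\phi(E')\le-\frac as\,(\sigma(su)-\sigma(0))+O(\eps n^2).
\ee
If $\sigma$ were affine on $[0,u]$, then (\ref{o1})--(\ref{o4}) would give $\lambda\le C\eps$. This is false for small $\eps$.
\end{proof}

\subsection{Spacings}

Let $\F$ be a face avoiding the origin. Choose a primitive $z$ with $u\cdot z\ge a>0$ on $\F$. Let $m\to\infty$, and take slopes $u_m\in\F\cap\inte N$ converging to $u$, with $T=m/(u_m\cdot z)$ an integer.

For each $m$ consider a sequence of measures $P_{\lambda,n}$ of slope $u_m$, with $0\le\lambda\le\lambda_0$ and $n\to\infty$. Assume that their spatial averages converge to a measure in $\M(\F)$. Limits in the next lemma are taken first along this sequence and then in $m$. Call $t\in\Z$ \emph{covered} if $Y_i\le t\le Y_i'$ for some $i$. Let $\rho$ be the expected density of covered integers, averaged over lines.

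\begin{lemma}\label{spacing}
\begin{enumerate}[(a)]
\item $\rho\to0$.
\item Let $\mathcal S\subset(0,\infty)$ be finite. If $\dist(S/m,\mathcal S)\to0$ in probability on a uniformly chosen line, then $1/(u\cdot z)\in\mathcal S$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Put $\delta_K=(aK-h(Kz)+h(0))_+$. For each $\nu\in\M(\F)$, the ergodic theorem gives $\E_\nu\delta_K=o(K)$. This expectation is subadditive in $K$ and continuous in $\nu$. Since $\M(\F)$ is compact, the estimate is uniform in $\nu$.

At both ends of an interval $I=[Y_i,Y_i']$ the height is $im+O(1)$. So the increments of $h$ over $K$ periods, summed over starting points in $I$, add up to $O(K^2)$. If $|I|\ge CK$, the corresponding translates of $\delta_K$ therefore add up to at least $aK|I|/2$. A union of such intervals has a subcover of multiplicity at most two. The shorter intervals cover density at most $CK/T$. Hence
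$$\rho\le \frac{CK}T+\frac{4\,\E\delta_K}{aK},$$
with $\E\delta_K$ spatially averaged. Take $K=\lfloor\sqrt m\rfloor$.

(b) For each $m$ choose one measure and one line, so that the covered density tends to zero and $\dist(S/m,\mathcal S)\to0$ in probability. The difference $S-(Y_1-Y_0')_+$ is at most the number of covered integers in $[Y_0,Y_1)$, so its mean is $o(m)$. By Proposition \ref{logconcave}, any subsequential limit
$$\gamma(t)=\lim\E\,(S/m-t)_+,\qquad t\ge0,$$
is log-concave. It is also convex and piecewise linear, with breakpoints in $\mathcal S$. It starts at $\gamma(0)=1/(u\cdot z)$ with slope $-1$. A log-concave function cannot have a convex corner where it is positive. So the first breakpoint is $1/(u\cdot z)$.
\end{proof}

\subsection{Faces meeting the interior}

\begin{lemma}\label{infinite}
Let $\F$ be a face with more than one point, which avoids the origin and meets $\inte N$. Then infinitely many points of $\F\cap\inte N$ are slopes of phases.
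\end{lemma}

\begin{proof}
This is clear if $\F$ has infinitely many extreme points in $\inte N$. Otherwise, since $\F\ne N$, the convex set $\F$ has an edge $\mathcal E$ meeting $\inte N$. (If $\F$ is a segment, then $\mathcal E=\F$.) Suppose that only finitely many points $u_1,\dots,u_k$ of $\mathcal E$ are slopes of phases.

Choose $z$ so that $u\cdot z$ is positive on $\F$ and nonconstant on $\mathcal E$. Choose $u\in\mathcal E\cap\inte N$ with $u\cdot z$ rational and different from every $u_j\cdot z$. The measure $P_{0,n}$ of slope $u$ does not depend on $m$. By patching and (\ref{usc}), a limit $\nu$ of its spatial averages lies in $\M(\F)$. The slope of $\nu$ lies in the edge $\mathcal E$, so the slopes of its ergodic components are among the $u_j$.

Let $m\to\infty$ through values for which $T$ is an integer. Outside a set of starting points of density $o(1)$, the height along the next $Cm$ periods of a line is then within $o(m)$ of an affine function with one of the rates $u_j\cdot z$. The points $Y_i$ are at least $cm$ apart. So all but a fraction $o(1)$ of them follow such a starting point within distance $o(m)$. For these, $Y_{i+1}-Y_i=m/(u_j\cdot z)+o(m)$. This contradicts Lemma \ref{spacing}(b).
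\end{proof}

\begin{prop}\label{interior}
A face which avoids the origin and meets $\inte N$ is a single point.
\end{prop}

\begin{proof}
Suppose not. The unit ball of $\|\cdot\|$ has finitely many vertices. By Lemma \ref{infinite} there are a vertex $b$, and phases $\nu_1,\nu_2$ with distinct slopes $u_1,u_2\in\F\cap\inte N$, such that $u_k\cdot b=\|u_k\|_*$ for $k=1,2$. Choose $z$ and the numbering so that $u\cdot z>0$ on $\F$ and $u_1\cdot z>u_2\cdot z$.

\emph{The perturbation.} Put $\tau_k=1/(u_k\cdot z)$, and choose $\tau_*$ with
$$\max(\tau_1,\|u_2\|_*\tau_2)<\tau_*<\tau_2.$$
For large even $m$ put $t_k=\lfloor m\tau_k\rfloor$ and $t_*=\lfloor m\tau_*\rfloor$. Let $B_k$ be the piece of $\ell$ from $0$ to $t_kz$. Let $J$ be a connected set within $O(1)$ of the segment from $\frac m2b$ to $t_*z-\frac m2b$. Choose $J$ so that its $m/2$-neighborhood $B_*$ contains $0$ and $t_*z$.

Both functions $u_k\cdot v$ increase along this segment, because $\tau_*>\|u_k\|_*\tau_k$. Hence, for each of the three sets,
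\be\label{range}
-O(1)\le u_k\cdot v\le t_\bullet\,u_k\cdot z+O(1)\qquad(v\in B_\bullet,\ k=1,2).
\ee
Define
$$\psi(s)=-2t_*+(t_*-s)_+-(t_1-s)_+-(t_2-s)_+.$$
Its successive slopes are $1,0,1,0$. Let $\chi$ be the affine function agreeing with $\psi$ at $t_1$ and $t_2$. Then, with $c$ independent of $m$,
\be\label{wells}
\psi(s)\le\chi(s)-c\,\dist(s,\{t_1,t_2\}).
\ee
Take $u_m=\theta_1u_1+\theta_2u_2$, where $\theta_1+\theta_2=1$, $\theta_k\to\frac12$, and $T=m/(u_m\cdot z)$ is an integer. Let $Z_{\lambda,n}$ be the partition function of $P_{\lambda,n}$. Below, $\eps_m$ denotes errors that tend to zero as $m\to\infty$ and do not depend on $\lambda$.

\emph{A lower bound.} Fill one period of the strip with boxes of side $L\gg m$, arranged in alternating bands of width about $L^2$ perpendicular to $u_1-u_2$. In the boxes put independent samples of $\nu_1$ and $\nu_2$, in proportions $\theta_1$ and $\theta_2$. Give their witnesses independent even offsets, uniform modulo $m$. Discard the atypical boxes, and patch the others to each other and to the labels. As $n\to\infty$ and then $L\to\infty$, this trial measure has $\mathrm{Ent}+\E\log W$ per unit area at least $\sum_k\theta_k\Phi(\nu_k)=-\sigma(u_m)$.

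The cluster $D_i$ has height $im$ for every witness extending the labels. So $n_\bullet(v)$ is at most the number of multiples of $m$ in $h(B_\bullet+v)$. In phase $k$, by (\ref{range}) and the ergodic theorem, this range has length at most $m(t_\bullet/t_k+\eps_m)$ with probability $1-\eps_m$.

If an interval of length $rm$ is shifted uniformly, the number $n'$ of multiples of $m$ in it satisfies $\E n'=r$ and $\E(n'-1)_+=(r-1)_+$. The summand in (\ref{Psi}) is bounded uniformly in $m$, and nonincreasing in each $n_\bullet$. So its mean in phase $k$ is at least $\psi(t_k)/t_k-\eps_m$. Since $\chi$ is affine,
$$\sum_k\theta_k\frac{\psi(t_k)}{t_k}=\frac{\chi(T)}T+O(1/m).$$
The Gibbs variational inequality now gives
\be\label{lower}
\liminf_{n\to\infty}\frac{\log Z_{\lambda,n}}{\text{area}}\ge-\sigma(u_m)+\lambda\Big(\frac{\chi(T)}T-\eps_m\Big).
\ee

Under $P_{\lambda,n}$ itself, $\log Z_{\lambda,n}=\mathrm{Ent}+\E\log W+\lambda\E\Psi$. For $\lambda>0$, we deduce from (\ref{usc}), (\ref{variational}) and (\ref{lower}) that
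\be\label{reward}
\liminf_{n\to\infty}\frac{\E\Psi}{\text{area}}\ge\frac{\chi(T)}T-\eps_m.
\ee
We also deduce that every limit of the spatial averages has $\Phi\ge-\sigma(u_m)-C\lambda$. So for each $m$ we can choose a sequence with $\lambda\to0$ and $n\to\infty$ along which (\ref{reward}) holds and the averages converge to a measure in $\M(\F)$. Lemma \ref{spacing} applies to these sequences.

\emph{An upper bound.} Consider a point $v$ at the start of segment $r$ of a line. Suppose that neither $r$ nor $r+t_\bullet$ is covered. Then every $D_i$ with $r<Y_i\le r+t_\bullet$ separates $v$ from $v+t_\bullet z$. It must meet $B_\bullet+v$, which is connected and contains both points. So
$$n_\bullet(v)\ge\Delta_\bullet:=\#\{i:r<Y_i\le r+t_\bullet\}.$$
Averaging over all $r$, we have $\E\Delta_\bullet=t_\bullet/T$ and $\E(\Delta_\bullet-1)_+=\E(t_\bullet-S)_+/T$. Therefore, on a uniformly chosen line,
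$$\frac{\E\Psi}{\text{area}}\le\frac{\E\psi(S)}T+O(\rho)+o(1)\qquad(n\to\infty).$$

Combine this with (\ref{wells}), (\ref{reward}), the identity $\E\chi(S)=\chi(T)$, and Lemma \ref{spacing}(a). We obtain $\E\dist(S/m,\{\tau_1,\tau_2\})\to0$. But $T/m$ converges to a point strictly between $\tau_1$ and $\tau_2$. This contradicts Lemma \ref{spacing}(b).
\end{proof}

\subsection{Faces in the boundary}

\begin{prop}\label{side}
A face contained in a side of $N$ is a single point.
\end{prop}

\begin{proof}
Suppose that $\F=\{\sigma=\alpha\}$ has two points and lies in the side $u\cdot z=\|z\|$, where $z$ is primitive. We show that rare defects gain more entropy than the supporting plane allows.

Call a height function \emph{tight} on a $z$-geodesic if it increases at every upward step. For a $z$-invariant law with mean increment $\|z\|$ per period, this holds almost surely on every $z$-geodesic. The vertices of a tight geodesic lie in distinct clusters. So no open cycle crosses it, and $W$ factorizes across it.

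Let $R$ be a strip between two disjoint $z$-geodesics, with a base point on each. The \emph{offset} of a witness is the height at the second base point minus the height at the first. Let $f_R(j)$ be the largest free energy per period among $z$-invariant laws on $R$ with tight sides and offset $j$.

First let $R$ lie between $\ell$ and $\ell+Mz'$, for a fixed large $M$. Define $u_j$ by $u_j\cdot z=\|z\|$ and $u_j\cdot Mz'=j$. Placing independent copies side by side shows that $f_R(j)\le-M\alpha(u_j)$. On the other hand $M\Phi(\nu)\le\E_\nu f_R(j)$ for $\nu\in\M(\F)$, by subadditivity. So equality holds for $\nu$-almost every offset. Since $\F$ has two points, it holds for two different offsets.

Write $M\alpha(u_j)=bj+\text{const}$. Call an offset of a strip $R'$ \emph{optimal} if it maximizes $f_{R'}(j)+bj$. If a $z$-geodesic cuts $R'$ in two without meeting its sides, the optimal offsets of $R'$ are the sums of those of the two parts. Cut $R$ repeatedly in this way, until no further cut is possible. One of the resulting substrips has two optimal offsets $j_1<j_2$.

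On the double strip $R\cup(R+Mz')$ we now have two optimal laws. The first uses offsets $j_2,j_1$ in the two copies of this substrip, and the second uses $j_1,j_2$. They use the same offsets elsewhere. Both have the same slope $u$ and free energy $-2M\alpha(u)$ per period. Normalize their witnesses $h,h'$ to agree on $\ell$. Then they agree on both outer sides, and $h'\le h$ on the sides of all the substrips.

We claim that one can switch from $h$ to $h'$, going upward, within a bounded number of periods and keeping the outer sides tight. It suffices to show that $h'(w)-h(v)\le d(v,w)$ when $w$ is far above $v$. If this failed, a shortest path from $v$ to $w$ would exceed length $\|z\|$ per period by only $O(1)$ in total. Decompose its projection to the cylinder into simple cycles, backtracks and a path of bounded length. One of the cycles must be the projection of a $z$-geodesic. Since no further cut was possible, the path meets a side of a substrip at some vertex $p$. But then
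$$h'(w)\le h'(p)+d(p,w)\le h(p)+d(p,w)\le h(v)+d(v,w),$$
which proves the claim.

Consider $t$ periods of the double strip. For each position of the switch, subadditivity gives configurations of total weight at least $ce^{-2Mt\alpha(u)}$. Positions more than a bounded distance apart give different configurations. This is because primal vertices of equal height on the two tight sides of a substrip are connected, so the configuration locally determines the offset. The total weight is thus at least $ct\,e^{-2Mt\alpha(u)}$.

Place such pieces side by side along a level line of $u$, to form a band. Stack the bands with gaps of bounded width, lowering the witness by a large even constant from each band to the next. The combined witness is $1$-Lipschitz, and its slope is $u'=(1-O(1/t))u$. Hence
$$\sigma(u')\le\alpha(u')-\frac{\log t-C}{2Mt}.$$
For large $t$ this contradicts $\sigma\ge\alpha$.
\end{proof}

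\begin{proof}[Proof of Theorem \ref{main}]
We have shown that every face is a point. Every interior slope has a supporting plane. So $\sigma$ is strictly convex in the interior, and each interior slope, being an extreme point of a face, is the slope of a phase. The maximum in $\max_u(x\cdot u-\sigma(u))$ is attained at only one point for each $x$. So this convex function of $x$ is differentiable, and hence $C^1$.
\end{proof}

\section{Limit shapes}\label{limitsection}

\subsection{Pairings and trees}

Let $U$ be a bounded Jordan domain with piecewise smooth boundary. Let $U_n$ be a disk made of tiles whose boundary approximates $n\,\partial U$ within bounded distance. Take a noncrossing pairing of some primal boundary vertices of $U_n$. Let $E_n$ be the event that each pair is connected and different pairs lie in different clusters.

Draw the pairs as disjoint chords. Let $\T_n$ be the tree with an even vertex for each chord and an odd vertex for each complementary region, joined according to incidence. Label each dual boundary vertex $v$ by its region $\xi_n(v)$. As in the strip, $E_n$ occurs exactly when there is a $\T_n$-valued witness extending $\xi_n$. Every such witness maps the cluster of a pair to its chord.

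We make two assumptions.
\begin{enumerate}
\item The $\T_n$ are subdivisions of a fixed finite tree, and their edge lengths divided by $n$ converge to positive limits. We write $\T$ for the limiting metric tree, and identify $\T_n/n$ with $\T$ linearly on each edge.
\item The labels $\xi_n$ are $1$-Lipschitz for $d$. There is a map $f_1:\R^2\to\T$, with Lipschitz constant less than $1$ for $\|\cdot\|$, such that $\dist(\xi_n(v)/n,f_1(v/n))\to0$ uniformly.
\end{enumerate}

Let $\mathcal A$ be the compact set of $1$-Lipschitz maps $f:\R^2\to\T$ equal to $f_1$ outside $U$. Where $f$ takes values in an open edge, $\nabla f$ is defined almost everywhere up to sign. Where it takes a vertex value we put $\nabla f=0$; at almost every such point $f$ is constant to first order. Since $\sigma$ is even, we can define
$$I(f)=\int_U\sigma(\nabla f).$$

\subsection{Limit shape theorem}

The following is the precise form of Theorem \ref{limitshape}.

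\begin{theorem}
The functional $I$ has a unique minimizer $f_0$ in $\mathcal A$. For the free measure $\phi_n$ on $U_n$,
$$\lim_{n\to\infty}n^{-2}\log\phi_n(E_n)=|U|\sigma(0)-I(f_0).$$
For every $\delta>0$ there is $c>0$ such that, for large $n$, the following holds with conditional probability at least $1-e^{-cn^2}$ given $E_n$: every witness $h$ extending $\xi_n$ satisfies
$$\max_{v\in U_n}\dist\big(h(v)/n,f_0(v/n)\big)\le\delta.$$
\end{theorem}

\begin{proof}
\emph{Convexity.} For $f,g\in\mathcal A$, let $[f,g]_t(x)$ be the point a fraction $t$ of the way from $f(x)$ to $g(x)$. Distance in a tree is convex. So the Lipschitz constant of $[f,g]_t$ is at most the corresponding average of those of $f$ and $g$. Where $f\ne g$, orient the gradients by the geodesic from $f(x)$ to $g(x)$. Almost everywhere on this set,
$$\nabla[f,g]_t=(1-t)\nabla f+t\nabla g,\qquad \nabla\dist(f,g)=\nabla g-\nabla f.$$
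Almost everywhere on $\{f=g\}$, the gradients of $f$, $g$ and $[f,g]_t$ agree up to sign. So $I([f,g]_t)$ is convex in $t$.

\emph{Weights near a given profile.} Fix $f\in\mathcal A$. By the theorems of Rademacher, Lebesgue and Vitali, we can cover all but an arbitrarily small part of $U$ by finitely many disjoint squares with two properties. On each square, $f$ is as close as we wish, relative to the side length, to a constant or to an affine map into one edge of $\T$. And the mean of $\sigma(\nabla f)$ on the square is as close as we wish to the value of $\sigma$ at that slope.

Cut along these squares and apply (\ref{sigmadef}). For every $\eta>0$ we obtain a neighborhood of $f$ such that, for large $n$, the configurations with a rescaled witness in this neighborhood have weight at most $e^{-n^2(I(f)-\eta)}$.

Conversely, suppose that $f$ has Lipschitz constant less than $1$. Put configurations counted by (\ref{sigmadef}) in slightly smaller squares. By Lemma \ref{patch} their witnesses can be patched to each other and to $\xi_n$. So, by Lemma \ref{convex}, every neighborhood of $f$ carries weight at least $e^{-n^2(I(f)+o(1))}$. The same holds for every $f\in\mathcal A$, as we see by replacing $f$ with $[f,f_1]_t$ and letting $t\to0$.

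These two bounds imply that $I$ is lower semicontinuous, so it has a minimizer. All limits of rescaled witnesses lie in $\mathcal A$. By compactness, the theorem follows once we know that the minimizer is unique.

\emph{Uniqueness.} Let $f$ and $g$ be minimizers. Then $k=[f,g]_{1/2}$ is a minimizer, and almost everywhere $\sigma$ is affine between the oriented gradients $\nabla f$ and $\nabla g$. Let $O$ be the set where these differ. By Theorem \ref{main}, at almost every point of $O$ the function $\sigma$ has no supporting plane at $\nabla k$.

A convex function with no subgradient at a point has directional derivative $-\infty$ there toward every interior point of its domain \cite[Theorem 23.3]{Rock}. The gradient of $f_1$ lies in $\inte N$, and the difference quotients of $\sigma$ along $[k,f_1]_t$ are bounded above. If $O$ had positive measure, monotone convergence would show that $I([k,f_1]_t)$ has derivative $-\infty$ at $t=0$. This is impossible, since $k$ is a minimizer. So $\dist(f,g)$ has zero gradient almost everywhere. It vanishes outside $U$, and therefore $f=g$.
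\end{proof}

\section{Open questions}

Spanning forests arise from the random-cluster model as $q\to0$, and there strict convexity is known \cite{Kenyon}. Our proof needs the FKG inequality, and so $q\ge1$. Does Theorem \ref{main} hold for $0<q<1$?

We have shown that every interior slope carries a phase, but not that the law of its clusters is unique. Is it? Where $\sigma$ is smooth, are the fluctuations of the clusters about the limit shape described by a Gaussian free field?

\end{document}
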